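# Magnon Band and Continuum of $S=1$ Antiferromagnetic Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the excitation spectrum of infinite spin chains at fixed momentum $Q$. Consider any finite-range chain whose translation-invariant ground state is unique and gapped. We prove that its continuum consists exactly of the sums of two excitations with total momentum $Q$, and that the rest of its spectrum consists of isolated bands. Using the recent proof of the Haldane gap, we deduce that the $S=1$ Heisenberg antiferromagnet has a single isolated triplet band near $Q=\pi$. This band gives a delta-function peak of positive weight in $S(Q,\omega)$. The continuum at $Q=0$ starts exactly at twice the gap. For the valence-bond solid chain, isolated peaks exist at $|Q|\ge0.64\pi$ and carry more than 94% of the intensity at $Q=\pi$. At $0<|Q|\le0.2\pi$, less than 25% of the intensity lies below the continuum.

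## I. INTRODUCTION

Haldane [1] predicted that the elementary excitation of an integer-spin antiferromagnetic chain is a massive triplet. Neutron scattering on the $S=1$ compound NENP shows a sharp branch from $Q=\pi$ down to about $0.3\pi$ [2]. The standard model is

$$\sum_x\big[\mathbf S_x\cdot\mathbf S_{x+1}-\beta(\mathbf S_x\cdot\mathbf S_{x+1})^2\big],\qquad \mathbf S_x^2=2. \tag{1}$$

The case $\beta=0$ is the antiferromagnetic Heisenberg (AFH) chain, and $\beta=-1/3$ is the valence-bond solid (VBS) chain [3].

Takahashi [4] diagonalized both chains with up to 20 sites. He concluded that for $|Q|>Q_c$ the lowest state gives a delta-function peak with over 90% of the intensity, while for $|Q|<Q_c$ it is the edge of a continuum. He estimated $Q_c\approx0.3\pi$ (AFH) and $0.4\pi$ (VBS). Earlier he had observed that the gap at $Q=0$ is about twice that at $Q=\pi$ [5]. Density-matrix renormalization has since given $Q_c\approx0.24\pi$ for the AFH chain [6]. All of these results are numerical.

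The AFH gap has now been proved by OpenAI [7], and Tasaki [8] has proved uniqueness of the translation-invariant ground state. A gap does not by itself give a particle, since the spectrum could begin with a continuum. Isolated bands have been constructed for weak perturbations of decoupled spins [9]. In the general theories of local excitations [10] and of scattering [11] their existence is an assumption, and Ref. [11] notes that no general criterion is known. The closest result we know is the isolated mass of the continuum $O(3)$ field [12]. It is obtained by state counting and by correlation inequalities for the classical $O(3)$ model.

In this paper we give a general criterion in one dimension, together with an exact formula for the continuum at every momentum. It is a spin-chain counterpart of the Hunziker–van Winter–Zhislin theorem for atoms [13], and it needs no small parameter. We then prove that the Haldane magnon exists in the infinite AFH chain and is visible in $S(Q,\omega)$. We do not determine $Q_c$.

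§2A defines the Hamiltonian at fixed momentum and states the general theorem. §2B bounds the number of excited spins by the energy. §2C shows that a state which cannot split into two excitations has bounded size. §2D completes the proof.

§3 treats the AFH chain, the VBS chain and $S=1/2$ chains. The Appendix proves that the lowest AFH triplet is nondegenerate and has positive intensity.

## II. ANALYTICAL METHOD

### A. Hamiltonian in momentum subspace

Consider an infinite chain of finite-dimensional spins with Hamiltonian $\sum_x\theta^x(h)$, where $\theta$ is the shift and $h$ has finite range. Let the Hamiltonian conserve the sum $M$ of an integer-valued on-site charge. For (1) the charge is $S^z$; in general it may be zero. We assume:

**(U)** Exactly one translation-invariant state $\rho$ minimizes the energy density. We normalize $\rho(h)=0$.

**(G)** For some $\gamma>0$ and all local $A$, $\ \rho(A^*[H,A])\ge\gamma\,(\rho(A^*A)-|\rho(A)|^2)$.

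Let $(\mathcal H,\Omega)$ be the GNS representation of $\rho$. It is irreducible by (G). The Hamiltonian $H$, the translation $U=e^{iP}$ and the charge $M$ commute on $\mathcal H$, with $H\Omega=M\Omega=0$ and $U\Omega=\Omega$. The gap is $\Delta=\inf\operatorname{spec}H|_{\Omega^\perp}\ge\gamma$.

An operator is *almost local* if it can be approximated in norm by operators on $[-r,r]$ with error $O(r^{-\infty})$. A bounded family $(A_x)$ is *uniformly local* if the $\theta^{-x}(A_x)$ are almost local uniformly in $x$. We use two known results.

1. By Lieb–Robinson bounds [14], a finite-time evolution with exponentially decaying interactions preserves uniform locality. For the dynamics $\tau_t$ of $H$ the constants grow polynomially in $t$. Hence, for a Schwartz function $f(E)=\int\hat f(t)e^{itE}dt$ and an almost local $A$,
$$A_f=\int\hat f(t)\,\tau_t(A)\,dt\ \text{ is almost local, and }\ A_f\Omega=f(H)A\Omega. \tag{2}$$

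2. De Roeck, Fraas and Carvalho [15] proved that a state satisfying (G) for a finite-range interaction has the form $\rho=\phi\circ\alpha$. Here $\phi$ is a pure product state and $\alpha$ is the time-one evolution of a time-dependent, exponentially decaying interaction. Neither need be translation invariant.

It follows that $\rho$ *clusters*. If a product of a fixed number of almost local operators splits into a left and a right group at distance $R$, its expectation factorizes up to $O(R^{-\infty})$.

For almost local $A,B$ put

$$\langle A,B\rangle_Q=\sum_xe^{-iQx}\big[\rho(A^*\theta^x(B))-\rho(A^*)\rho(B)\big]. \tag{3}$$

This form is positive semidefinite and smooth in $Q$. Dividing out null vectors and completing gives the space $\mathcal H_Q$ of excitations with momentum $Q$. The maps $\tau_t$ act on it as a unitary group $e^{itH(Q)}$, and $f(H(Q))A=A_f$. If $\rho(A)=\rho(B)=0$, Fourier inversion gives

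$$\langle A\Omega,F(H,P,M)B\Omega\rangle=\int\frac{dQ}{2\pi}\langle A,F(H(Q),Q,M)B\rangle_Q. \tag{4}$$

The dynamical structure factor $S(Q,\omega)$ is the spectral measure of $H(Q)$ in the vector $S_0^z$.

Let $\mathrm{Sp}_m(Q)$ be the spectrum of $H(Q)$ at charge $m$, and let $E_m(Q)$ be its bottom. By the *continuum* we mean the essential spectrum. Its complement in $\mathrm{Sp}_m(Q)$ consists of isolated eigenvalues of finite multiplicity, which we call *discrete levels*.

**Theorem 1.** *Assume (U) and (G).*

*(a) For every $Q$ and $m$, the continuum is exactly*

$$\bigcup_{k,m'}\big[\mathrm{Sp}_{m'}(k)+\mathrm{Sp}_{m-m'}(Q-k)\big]. \tag{5}$$

*In particular its lower edge is*

$$E^c_m(Q)=\min_{k,m'}\big[E_{m'}(k)+E_{m-m'}(Q-k)\big]\ \ge\ 2\Delta. \tag{6}$$

*(b) Let $e_0$ be a discrete level of multiplicity $n$ at $(Q_0,m)$. For every sufficiently small open interval $J\ni e_0$, and all $Q$ close enough to $Q_0$, the spectrum in $J$ consists of exactly $n$ levels counted with multiplicity. Their total weight in any almost local vector is smooth in $Q$.*

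### B. Number of excited spins

We call the images of the single-site algebras under $\alpha^{-1}$ the *dressed spins*. In terms of them $\Omega$ is a product vector. Let $n_x$ be the projection of dressed spin $x$ onto the complement of its vacuum state. Put $\mathcal N_X=\sum_{x\in X}n_x$ and $\mathcal N=\mathcal N_{\mathbb Z}$. Configurations with finitely many excited dressed spins form an orthonormal basis of $\mathcal H$. Let $\mathbb E_X$ denote the partial vacuum expectation over the dressed spins outside $X$.

**Lemma 1.** *Let $(A_x)$ be uniformly local with $A_x\Omega=0$. Then $A_x=\sum_{r\ge0}A_{x,r}$, where $A_{x,r}$ acts on the dressed spins in $X=[x-r,x+r]$, annihilates $\Omega$, and has norm at most $a_r=O(r^{-\infty})$. Moreover*

$$\sum_x\|A_x\psi\|^2\le C\langle\psi,\mathcal N\psi\rangle. \tag{7}$$

*If $A_x$ is self-adjoint, then so is $A_{x,r}$, and $\pm A_{x,r}\le a_r\mathcal N_X$.*

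*Proof.* Take the successive differences of $\mathbb E_{[x-r,x+r]}(A_x)$. Each of these annihilates $\Omega$. Thus $A_{x,r}=A_{x,r}q_X$, where $q_X=1-\prod_{y\in X}(1-n_y)\le\mathcal N_X$. In the self-adjoint case $A_{x,r}=q_XA_{x,r}q_X$, which gives the last assertion. The Schwarz inequality gives (7) with $C=(\sum a_r)\sum(2r+1)a_r$. ∎

**Lemma 2.** *There is $c>0$ such that $H\ge c\,\mathcal N$ as quadratic forms.*

*Proof.* We use the energy filter of Hastings and Kitaev [16], followed by an average over blocks in the spirit of Knabe [17].

Choose a smooth real even $f$ supported in $(-\Delta,\Delta)$ with $f(0)=1$. Then $g_x=\theta^x(h_f)$ is self-adjoint, and $g_x\Omega=0$ by (2). Since $\tau_t$ commutes with its generator, $\sum_x[g_x,A]=[H,A]$ for almost local $A$. By Lemma 1, $H=\sum_{x,r}g_{x,r}$ on finite configurations. These span a core for $H$, because they approximate in graph norm the vectors $A\Omega$ with $A$ almost local, and the latter are invariant under $e^{itH}$.

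For an interval $I$ put $H_I=\sum_{x,r}\mathbb E_I(g_{x,r})$. This is the compression of $H$ to states whose excited dressed spins lie in $I$. We claim that for each $K>0$ there is a length $\ell$ such that

$$H_I\ge (K/\ell)\,\mathcal N_I\qquad\text{for all }I\text{ of length }\ell. \tag{8}$$

Suppose not. Both sides annihilate $\Omega$. So for each $\ell$ there are an interval $I$ and a unit vector $\psi\perp\Omega$, excited only in $I$, with

$$\Delta\le\langle\psi,H\psi\rangle<(K/\ell)\langle\psi,\mathcal N_I\psi\rangle\le K. \tag{9}$$

Along a subsequence, the states $\nu_\ell=\ell^{-1}\sum_{x\in I}\langle\psi,\theta^x(\cdot)\psi\rangle$ converge to a translation-invariant state $\nu$. The term $g_{x,r}$ annihilates $\psi$ when $r<\operatorname{dist}(x,I)$, so $\sum_{x\notin I}|\langle\psi,g_x\psi\rangle|$ is bounded uniformly in $\ell$. With (9) this gives $\nu(h_f)=0$. The energy density of a translation-invariant state is conserved in time, so $\nu(h)=\nu(h_f)=0$. By (U), $\nu=\rho$.

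The positive operators $\theta^{-x}(n_x)$ form a precompact set in norm, by uniform locality. Choose among them a finite $\epsilon$-net $B_1,\dots,B_j$. Then

$$\ell^{-1}\langle\psi,\mathcal N_I\psi\rangle\le\epsilon+\sum_i\nu_\ell(B_i)\longrightarrow\epsilon,$$

since $\rho(B_i)=0$. For $\epsilon<\Delta/K$ this contradicts (9), and (8) follows.

Now partition the chain into blocks $I$ of length $\ell$. A term $g_{x,r}$ contributes to $H-\sum_IH_I$ only if $X=[x-r,x+r]$ is cut by the partition. The map $\mathbb E_I$ is positive and $\mathbb E_I(\mathcal N_X)=\mathcal N_{X\cap I}$. The contribution is therefore

$$g_{x,r}-\sum_I\mathbb E_I(g_{x,r})\ge-2a_r\mathcal N_X.$$

At most $2r$ of the $\ell$ possible partitions cut $X$. Averaging over the partitions gives

$$H\ge\frac{K-C_0}{\ell}\,\mathcal N,\qquad C_0=\sum_r4r(2r+1)a_r.$$

Take $K=C_0+1$. ∎

Filtering the on-site charge, with its mean subtracted, gives in the same way $\pm M\le C\mathcal N\le C'H$. Thus only finitely many charges occur below a given energy.

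### C. Size of an excitation

Let $\Sigma\subset\mathbb R\times\mathbb T\times\mathbb Z$ be the joint spectrum of $(H,P,M)$ on $\Omega^\perp$, and put $\Sigma_2=\Sigma+\Sigma$. The part of $\Sigma$ below any energy is compact, so $\Sigma_2$ is closed. Let $\mathcal D$ multiply a configuration by the distance between its first and last excited dressed spins, with $\mathcal D\Omega=0$.

**Lemma 3.** *If $F$ is smooth, has compact support and vanishes on $\Sigma_2$, then $\mathcal D^{1/2}F(H,P,M)$ is bounded.*

*Proof.* We move the right-hand part of a state into a second copy of the chain. This imitates the splitting of Fock space used by Dereziński and Gérard [18]. A subscript 2 on an operator or automorphism denotes its total action on both copies.

Let $W_x$ be the self-adjoint unitary on $\mathcal H\otimes\mathcal H$ which exchanges the two copies of all dressed spins $y>x$. It fixes $\Omega\otimes\Omega$. It implements $\alpha_2^{-1}w_x\alpha_2$, where $w_x$ is the automorphism exchanging the original spins $y>x$.

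Consider automorphisms $\zeta$ of the doubled chain such that $\zeta^{\pm1}$ preserve uniform locality and

$$\zeta w_x\zeta^{-1}=\operatorname{Ad}(u_x)\,w_x\quad\text{for a uniformly local family of unitaries }u_x. \tag{10}$$

They form a group. It contains the charge rotations, with $u_x=1$, and the shift, with $u_x$ the exchange at one site.

It also contains $\alpha_2$ and $\tau_t\otimes\tau_t$, uniformly for $|t|\le1$. Indeed, let $\zeta_t$ be either doubled evolution. The exchange $w_x$ leaves every term of its generator unchanged except those crossing the bond $(x,x+1)$. The generator of $w_x\zeta_tw_x$ therefore differs from that of $\zeta_t$ by a uniformly local $Y_x(t)$. Hence $w_x\zeta_tw_x=\operatorname{Ad}(z_x)\zeta_t$, where $\dot z_x=iz_x\zeta_t(Y_x(t))$ and $z_x(0)=1$. Truncating $\zeta_t(Y_x(t))$ shows that $z_x$ is uniformly local. This gives (10) with $u_x=w_x(z_x)$.

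Let $\mathcal U$ be $e^{itH_2}$ with $|t|\le1$, or $U_2^{\pm1}$, or $e^{i\varphi M_2}$. Apply (10) to $\alpha_2^{-1}$ and to $\operatorname{Ad}(\mathcal U)\,\alpha_2^{-1}$. By irreducibility,

$$\mathcal UW_x\mathcal U^*=v_xW_x=W_xv_x^*$$

for uniformly local unitaries $v_x$. They fix $\Omega\otimes\Omega$, because $\mathcal U$ and $W_x$ do. Lemma 1 for the doubled chain and Lemma 2 now give

$$\sum_x\|[\mathcal U,W_x]\Psi\|^2=\sum_x\|(v_x^*-1)\mathcal U\Psi\|^2\le C\langle\Psi,H_2\Psi\rangle. \tag{11}$$

All these unitaries commute with $H_2$. By the Leibniz rule, the left side of (11) for $e^{itH_2}U_2^ye^{i\varphi M_2}$ is at most $C(1+|t|+|y|)^2\langle\Psi,H_2\Psi\rangle$. The operator $F_2=F(H_2,P_2,M_2)$ is a superposition of such unitaries with rapidly decreasing coefficients. Therefore

$$\sum_x\|[F_2,W_x]\Psi\|^2\le C_F\langle\Psi,H_2\Psi\rangle. \tag{12}$$

Let $\mathcal R$ project onto $\Omega^\perp\otimes\Omega^\perp$. The joint spectrum on this subspace is $\Sigma_2$, so $\mathcal RF_2=0$. For a unit vector $\xi$, the number $\|\mathcal RW_x(\xi\otimes\Omega)\|^2$ is the probability that excited spins lie on both sides of the bond $(x,x+1)$. Its sum over $x$ is $\|\mathcal D^{1/2}\xi\|^2$. Writing $F$ for $F(H,P,M)$, we obtain

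$$\|\mathcal D^{1/2}F\psi\|^2=\sum_x\|\mathcal R[W_x,F_2](\psi\otimes\Omega)\|^2\le C_F\langle\psi,H\psi\rangle.$$

Since $F$ has compact support, we may restrict $\psi$ to bounded energy. ∎

### D. Discrete levels and continuum

We now prove Theorem 1. Let $\mathcal G$ be the set of $(e,Q,m)$ with $e\in\mathrm{Sp}_m(Q)$. By (4) and the continuity of (3), $\Sigma$ is the closure of $\mathcal G$.

*Points outside $\Sigma_2$.* Let $(e_0,Q_0,m)\notin\Sigma_2$. Choose $F$ as in Lemma 3, with $0\le F\le1$ and $F=1$ on a neighborhood $J_0\times O\times\{m\}$ of this point. Let $\Pi_R$ project onto the nonvacuum configurations with $\mathcal D\le R$. For $\psi\perp\Omega$, Lemma 3 gives

$$\|(1-\Pi_R)F\psi\|\le CR^{-1/2}\|\psi\|.$$

Fix $R$ so that the right side is at most $\|\psi\|/4$.

The range of $\Pi_R$ has an orthonormal basis $b_{x,j}\Omega$, where $x$ is the first excited site and $j$ runs over a finite set. The $b_{x,j}$ are uniformly local. Approximate them by operators $b'_{x,j}$ of zero mean acting on the original spins in $[x-\ell,x+\ell]$. By clustering, the Gram matrix of the vectors $(b_{x,j}-b'_{x,j})\Omega$ has entries at most $\epsilon_\ell(1+|x-x'|)^{-2}$, with $\epsilon_\ell\to0$. Its norm is below $1/16$ for large $\ell$.

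Expand $\theta^{-x}(b'_{x,j})$ in a basis $A_1,\dots,A_p$ of the zero-mean operators on $[-\ell,\ell]$. The coefficients are bounded uniformly in $x$, so

$$\|F\psi\|\le C\Big(\sum_{x,i}|\langle U^xA_i\Omega,F\psi\rangle|^2\Big)^{1/2}+\tfrac12\|\psi\|.$$

Insert $\psi=\chi(P)B\Omega$, where $\rho(B)=0$ and $|\chi|^2$ tends to a delta function at $Q\in O$. By (4), Parseval's identity and continuity, the same inequality holds in $\mathcal H_Q$ without the sum over $x$. It extends from the vectors $B$ to all of $\mathcal H_Q$. Hence, for some $c_1>0$,

$$\sum_{i=1}^p|\langle A_i,u\rangle_Q|^2\ge c_1\|u\|^2 \tag{13}$$

for every $Q\in O$ and every $u\in\mathcal H_Q$ with charge $m$ and energy in $J_0$. This spectral subspace has dimension at most $p$, so $e_0$ is not in the continuum.

*Continuity of the levels.* We stay at charge $m$. Take a smooth $f$ with $0\le f\le1$, equal to one on an open interval $J\ni e_0$. Let its support lie in $J_0$ and contain no point of $\mathrm{Sp}_m(Q_0)$ other than possibly $e_0$. The matrix

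$$G_{ij}(Q)=\langle A_i,f(H(Q))\,1_{M=m}A_j\rangle_Q$$

is smooth in $Q$.

If $e_0\notin\mathrm{Sp}_m(Q_0)$, then $G(Q_0)=0$. A level in $J$ would force $\operatorname{tr}G(Q)\ge c_1$ by (13), so there is none for $Q$ near $Q_0$. Thus $\Sigma\setminus\Sigma_2\subset\mathcal G$.

If $e_0\in\mathrm{Sp}_m(Q_0)$, the preceding paragraph shows that the compact set $\operatorname{supp}f\setminus J$ contains no spectrum for $Q$ near $Q_0$. Then $f(H(Q))$ is the spectral projection for $J$. By (13) its rank equals that of $G(Q)$, and the nonzero eigenvalues of $G(Q)$ are at least $c_1$. The rank is therefore locally constant. This gives (b), once (a) is proved.

*Sums of two excitations.* Here we refine the usual argument for additivity of the spectrum in local field theory (cf. [11]). Let $e_i\in\mathrm{Sp}_{m_i}(k_i)$ for $i=1,2$, let $Q=k_1+k_2$, and let $0<\epsilon<\Delta$. By (2) there are almost local $B_i$ of charge $m_i$, with energy transfer within $\epsilon$ of $e_i$, such that $\|B_i\|_{k_i}>0$. They have zero mean.

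The operator $C_R=B_1\theta^R(B_2)$ has charge $m_1+m_2$ and energy transfer within $2\epsilon$ of $e_1+e_2$. It defines a vector in the corresponding spectral subspace of $\mathcal H_Q$. In the sum (3) for $\|C_R\|_Q^2$, four operators sit at $0,R,x,x+R$. Clustering gives the following.

- For $|x|\le R/2$, the bracket is $\rho(B_1^*\theta^xB_1)\,\rho(B_2^*\theta^xB_2)+O(R^{-\infty})$.
- For $R/2<|x|\le2R$, the leftmost operator is isolated and has zero mean, so the bracket is $O(R^{-\infty})$.
- For $|x|>2R$, the bracket is $O(|x|^{-\infty})$ uniformly in $R$.

Consequently

$$\lim_{R\to\infty}\|C_R\|_Q^2=\int\frac{dk}{2\pi}\,\|B_1\|_k^2\,\|B_2\|_{Q-k}^2>0. \tag{14}$$

For fixed local $A$ we have $\langle A,C_R\rangle_Q\to0$ by the same estimates. Indeed, one of the $B_i$ is always outermost and at distance at least $R/2$ from the other two operators. Thus $C_R$ tends to zero weakly but not in norm, and the spectral subspace has infinite dimension. As $\epsilon$ is arbitrary, $e_1+e_2$ lies in the continuum.

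It remains to show that $\Sigma=\mathcal G$, which we do by induction on the energy in steps of $\Delta$. A point of $\Sigma$ outside $\Sigma_2$ is in $\mathcal G$. A point of $\Sigma_2$ is the sum of two points of $\Sigma$ whose energies are lower by at least $\Delta$. These are in $\mathcal G$ by induction, so their sum is in the continuum. Hence the section of $\Sigma_2$ at $(Q,m)$ equals (5) and is exactly the continuum. ∎

## III. RESULTS FOR SPIN CHAINS

### A. Isotropic Heisenberg chain

We use two results, both of which rest on computer-assisted estimates.

- Rings of even length $L\ge2304$ have a unique ground state $\Omega_L$ and a gap larger than $(\ln20)/784$ (Ref. [7], Theorem 1.1).
- The infinite chain has exactly one translation-invariant ground state. It is the limit of the $\Omega_L$, satisfies (G), and is invariant under rotations and reflections (Ref. [8], Theorems 2.1 and 2.2).

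A translation-invariant minimizer of the energy density is a ground state [19], so (U) holds. Every multiplet of nonzero spin has a member with $M=1$. Thus $E_1(Q)$ is the lowest energy with nonzero spin. Put $\Delta_t=E_1(\pi)$.

**Theorem 2.** *The infinite $S=1$ AFH chain has the following properties.*

*(a) For all $Q$, $\ E_1(Q)\ge\Delta_t$ and $E_1^c(Q)\ge\Delta_t+\Delta$.*

*(b) There are $Q_1<\pi$ and $\eta>0$ such that, for $Q_1<|Q|\le\pi$, the lowest level of nonzero spin is exactly one triplet, and*

$$S(Q,\omega)=Z(Q)\,\delta(\omega-E_1(Q))+S'(Q,\omega). \tag{15}$$

*Here $E_1$ and $Z$ are smooth, $Z(Q)>0$, and $S'$ vanishes for $\omega<E_1(Q)+\eta$.*

*(c) At $Q=0$ the continuum, taken over all spin sectors, starts exactly at $2\Delta$.*

*Proof.* Multiply the $S^z$ basis vectors by the Marshall sign $(-1)^{\sum_{x\,\rm odd}S_x^z}$ [20]. Let $H_L$ be the ring Hamiltonian minus its ground-state energy. Its off-diagonal elements are now nonpositive. Hence $\Omega_L$ and $T_t=e^{-tH_L}$ have nonnegative entries.

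We call a local operator *nonnegative* if its entries in this basis are nonnegative. The permutation $V$ which shifts the basis vectors commutes with $H_L$ and fixes $\Omega_L$. For $A$ of charge one, $VAV^{-1}=-\theta(A)$.

Apply (2) with a Schwartz function equal to $e^{-tE}$ for $E\ge0$. The Lieb–Robinson bound then gives, for local $A,B$ of charge one,

$$(-1)^x\langle A\Omega,U^xe^{-tH}B\Omega\rangle=\lim_{L\to\infty}\langle A\Omega_L,V^xT_tB\Omega_L\rangle. \tag{16}$$

The right side is nonnegative if $A$ and $B$ are. For such $A$,

$$\langle A,e^{-tH(Q)}A\rangle_Q\le\langle A,e^{-tH(\pi)}A\rangle_\pi\le e^{-t\Delta_t}\|A\|_\pi^2 .$$

These $A$ span a dense subspace at charge one, so $E_1(Q)\ge\Delta_t$. In (6) with $m=1$, at least one of the two charges is nonzero, and $E_{m'}\ge E_1$ for $m'\ne0$. This proves (a).

By Theorem 1, $\Delta_t$ is a discrete level at $Q=\pi$ and $M=1$. The Appendix shows that it is simple and that its eigenvector overlaps $S_0^+$. By Theorem 1(b), for $Q$ near $\pi$ a fixed interval around $\Delta_t$ contains one simple level, whose weight in $S_0^+$ is smooth and positive. By (a) this level is $E_1(Q)$. It has spin one because it overlaps $S_0^+$.

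By rotation invariance, $S(Q,\omega)$ is half the spectral measure of $S_0^+$, which gives (15). With $f$ as in §2D,

$$2Z(Q)E_1(Q)=\langle S_0^+,H(Q)f(H(Q))S_0^+\rangle_Q,$$

so $E_1$ is smooth. This proves (b).

Finally, since $\Sigma=\mathcal G$, the energy $\Delta$ is attained at some momentum $k$. By reflection it is attained also at $-k$. Then (c) follows from (5). ∎

### B. VBS chain

Up to a constant, the Hamiltonian is $2\sum_x\mathsf P_x$, where $\mathsf P_x$ projects sites $x,x+1$ onto spin two. Conditions (U) and (G) were proved in Ref. [3]. The semidefinite-programming certificate of Rai et al. [21] bounds the gap of $\sum_x\mathsf P_x$ on all large rings below by $0.34976$. We may therefore take $\gamma=0.6995$.

For $Q\ne0$, let $\mu_Q$ be $S(Q,\omega)$ normalized to total weight one. Its mean is known [22]. We also need its variance:

$$\omega_Q=\tfrac{10}{27}(5+3\cos Q),\qquad \int(\omega-\omega_Q)^2d\mu_Q=\tfrac4{27}\,\omega_Q. \tag{17}$$

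To derive (17), use the Cartesian basis, in which the ground state is the matrix product of $\sigma^a/\sqrt3$. Let $|x\rangle$ be the state with $\sigma^z$ inserted on the bond $(x,x+1)$ [17,23]. Then

$$S_x^z\Omega=\tfrac12(|x\rangle-|x-1\rangle),\qquad\langle x|y\rangle=(-\tfrac13)^{|x-y|},\qquad \mathsf P_y|x\rangle=0\quad(y\ne x).$$

Thus $\mu_Q$ is the normalized spectral measure of the Bloch wave of $|x\rangle$, whose squared norm is $4/(5+3\cos Q)$.

The projection $\mathsf P_x$ replaces $\sigma^a\sigma^z\sigma^b$ by its symmetric traceless part

$$K^{ab}=\delta_{az}\sigma^b+\delta_{bz}\sigma^a-\tfrac23\delta_{ab}\sigma^z.$$

The sum $\sum_aK^{ab}\sigma^a$ equals $10/3$ for $b=z$, and $\frac53\sigma^b\sigma^z$ otherwise. Therefore

$$\langle x|\mathsf P_x|x\rangle=\frac1{18}\sum_{a,b}\operatorname{Tr}(K^{ab})^2=\frac{20}{27},$$

$$\langle x|\mathsf P_x\mathsf P_{x+1}|x+1\rangle=\frac1{54}\sum_b\operatorname{Tr}\Big(\sum_aK^{ab}\sigma^a\Big)^2=\frac{50}{243}.$$

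For $|x-y|\ge2$ the projections commute, so $\langle x|\mathsf P_x\mathsf P_y|y\rangle=0$. The first moment is thus $\omega_Q$. The second is $\omega_Q(2+\frac{10}9\cos Q)=\omega_Q(\omega_Q+\frac4{27})$, which proves (17).

**Theorem 3.** *The infinite VBS chain has the following properties.*

*(a) The delta-function peaks below the continuum carry a fraction at least $2-\omega_Q/\gamma$ of the intensity. This fraction is positive for $|Q|\ge0.64\pi$, exceeds 90% for $|Q|\ge0.93\pi$, and exceeds 94% at $Q=\pi$.*

*(b) For $0<|Q|\le0.2\pi$ they carry less than $1/4$. As $Q\to0$, the limit superior of their fraction is at most $1/6$.*

*(c) At $Q=0$ the continuum starts exactly at $2\Delta$.*

*Proof.* The measure $\mu_Q$ is supported in $[\gamma,\infty)$, and below $2\gamma$ it is discrete by Theorem 1. Markov's inequality bounds its weight in $[2\gamma,\infty)$ by $(\omega_Q-\gamma)/\gamma$. This gives (a).

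For (b), put two triplets of momentum $\pi+Q/2$ in (6). Since the bottom of $\mu_k$ is at most $\omega_k$,

$$E_1^c(Q)\le2\omega_{\pi+Q/2}=\omega_Q-\tfrac{10}{27}\,d,\qquad d=3\cos Q+6\cos\tfrac Q2-5.$$

The variance (17) is at most $\frac{16}{5}(\frac{10}{27})^2$. By the one-sided Chebyshev inequality, the weight below $E_1^c(Q)$ is at most $16/(16+5d^2)$. We have $d>3.13$ for $|Q|\le0.2\pi$, and $d\to4$ as $Q\to0$.

Part (c) follows as in Theorem 2. ∎

### C. $S=1/2$ chains

The $S=1/2$ AFH chain is gapless, so Theorem 1 does not apply. This agrees with the finding of Ref. [4] that its lowest state is always a continuum edge.

A gap alone is not enough either. The all-up state of the Ising ferromagnet satisfies (G) but not (U). Reversing an interval of any length costs the same energy $\Delta$, so the essential spectrum starts at $\Delta$ at every momentum. Lemma 2 is the step that fails.

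## IV. CONCLUSION AND DISCUSSION

For infinite chains we have established the following.

1) Under (U) and (G), the continuum is given by (5). The lowest state at each momentum is either a discrete level or the edge (6). By iterating (5), every point of the excitation spectrum is a finite sum of discrete levels.

2) The $S=1$ AFH chain has one isolated triplet band near $Q=\pi$, and this band gives a delta-function peak of positive weight.

3) In both the AFH and VBS chains, the continuum at $Q=0$ starts at twice the gap. In the VBS chain, the weight below the continuum falls from over 94% at $Q=\pi$ to under 25% at small $Q$.

Several numerical conclusions of Refs. [4,6] remain unproved. We have not excluded a weak discrete level at small $Q$, so we have not shown that $Q_c>0$. For the AFH chain, $Q_1$ and $Z(Q)$ are not explicit. We have also not excluded a singlet below $\Delta_t$, although such a state would not appear in $S(Q,\omega)$. For the VBS chain, the percentages refer to all discrete peaks below the continuum together.

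A recent preprint of Teufel on low-energy states and gap stability in spin chains, which we know only through its description in Ref. [24], may overlap with the auxiliary Lemma 2.

## APPENDIX: Proof of nondegeneracy and positive intensity

We adapt the Perron–Frobenius argument [13], using the notation of §3A. The letters $A,B$ denote local operators of charge one. Inequalities and absolute values of vectors and operators are taken entrywise in the Marshall basis.

Put $\hat A=L^{-1/2}\sum_xV^xA\Omega_L$. The uniform gap gives exponential clustering on the rings, uniformly in $L$ [25]. We may therefore sum (16) over $x$:

$$\langle\hat A,T_t\hat B\rangle\to\langle A,e^{-tH(\pi)}B\rangle_\pi\qquad(t\ge0). \tag{A1}$$

Let $\mathcal E$ be the eigenspace of $H(\pi)$ with energy $\Delta_t$ and charge one. It is invariant under complex conjugation in the Marshall basis. We shall show that $\langle S_0^+,\Psi\rangle_\pi\ne0$ for every real unit vector $\Psi\in\mathcal E$. This gives both $\dim\mathcal E=1$ and the positive intensity.

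*Step 1: the positive part of $\Psi$.* Choose real $A_n\to\Psi$ in $\mathcal H_\pi$. Put $u=\hat A_{n(L)}$, where $n(L)\to\infty$ so slowly that $\limsup_L\|u-\hat A_n\|\le\|\Psi-A_n\|_\pi$ for each $n$. With $\lambda_t=e^{-t\Delta_t}$, (A1) gives $\|(T_t-\lambda_t)u\|\to0$.

Since $|\hat A_n|\le\widehat{|A_n|}$, we have $\limsup_L\|T_t|\hat A_n|\|\le C_n\lambda_t$ for all $t$. The spectral weight of $|\hat A_n|$ below $\Delta_t-\epsilon$ therefore tends to zero for every $\epsilon>0$. Letting $n\to\infty$ gives $\limsup_L\|T_t|u|\|\le\lambda_t$.

On the other hand, $\langle|u|,T_t|u|\rangle\ge\langle u,T_tu\rangle\to\lambda_t$. Together these give $\|(T_t-\lambda_t)|u|\|\to0$. For $p=\max(u,0)$ it follows that

$$\|(T_t-\lambda_t)p\|\to0. \tag{A2}$$

*Step 2: an invariant set of configurations.* Enumerate the matrix units $B_n$ of charge one on finite intervals. Put $\Phi=\sum_nc_n\hat B_n$, summed over those which fit in the ring. Choose the $c_n>0$ independent of $L$ and so small that $\|\Phi\|\le1$. Every nonnegative $A$ satisfies $\hat A\le C_A\Phi$ for large $L$.

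For $\delta>0$, let $\chi=\chi_\delta$ be the indicator of the configurations on which $u>\delta\Phi$, and let $\bar\chi=1-\chi$. It commutes with $V$, and

$$0\le\bar\chi p\le\delta\Phi,\qquad\|p-\chi u\|\le\delta. \tag{A3}$$

We write $\operatorname{Lim}$ for the limit $L\to\infty$ followed by $\delta\downarrow0$. Both limits are taken along fixed ultrafilters, so that they exist for bounded quantities.

For $\delta'>\delta$ we have $\chi_\delta\Phi\le p/\delta'+(\chi_\delta-\chi_{\delta'})\Phi$. Put $m(\delta)=\lim_L\|\chi_\delta\Phi\|^2$, which is bounded and monotone. By (A2) and (A3),

$$\lim_L\langle\bar\chi_\delta\Phi,T_t\chi_\delta\Phi\rangle\le\delta/\delta'+\big(m(\delta)-m(\delta')\big)^{1/2}.$$

Let $\delta\downarrow0$ and then $\delta'\downarrow0$. We obtain $\operatorname{Lim}\langle\bar\chi\Phi,T_t\chi\Phi\rangle=0$.

For nonnegative $A,B$, the quantity $\langle\bar\chi\hat A,T_t\chi\hat B\rangle$ is the sum over $x$ of the nonnegative terms $\langle\bar\chi V^xA\Omega_L,T_t\chi B\Omega_L\rangle$. Keeping only $x=0$ gives

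$$\operatorname{Lim}\langle\bar\chi A\Omega_L,T_t\chi B\Omega_L\rangle=0. \tag{A4}$$

*Step 3: invariance under a single hop.* Put $\xi=\chi B\Omega_L$ and $\xi'=\bar\chi A\Omega_L$, with $A,B$ nonnegative. We have $\|(T_t-1)B\Omega_L\|\le Ct$. By (A4),

$$\operatorname{Lim}\|(T_t-1)\xi\|^2\le2\operatorname{Lim}\langle\xi,(1-T_t)\xi\rangle=2\operatorname{Lim}\langle\xi,(1-T_t)B\Omega_L\rangle\le C't.$$

The same bound holds for $\xi'$.

Let $-Y$ be the off-diagonal part of one bond term, so that $Y$ is nonnegative, and put $H'=H_L+Y$. Duhamel's formula reads

$$T_t=e^{-tH'}+\int_0^tT_{t-s}\,Y\,e^{-sH'}ds.$$

The first term has nonnegative entries. Also $\|e^{-sH'}-T_s\|\le Cs$ for $s\le1$, and $\|(T_s-1)\xi\|$ increases with $s$. Hence

$$0=\operatorname{Lim}\langle\xi',T_t\xi\rangle\ge t\operatorname{Lim}\langle\xi',Y\xi\rangle-Ct^{3/2}.$$

Since $\langle\xi',Y\xi\rangle\ge0$, letting $t\downarrow0$ shows that its limit is zero. By linearity,

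$$\operatorname{Lim}\langle A\Omega_L,[\chi,Y]B\Omega_L\rangle=0\quad\text{for all }A,B. \tag{A5}$$

*Step 4: irreducibility.* Define an operator $\Lambda$ on the charge-one subspace of $\mathcal H$ by

$$\langle A\Omega,\Lambda B\Omega\rangle=\operatorname{Lim}\langle A\Omega_L,\chi B\Omega_L\rangle.$$

It is self-adjoint with spectrum in $[0,1]$. It commutes with local diagonal operators, and with every $Y$ by (A5).

Any two configurations of equal charge on an interval are connected by hops inside it. These operators therefore generate all local operators of charge zero. The latter act irreducibly on each charge subspace, because the full algebra is irreducible and can be averaged over rotations about the $z$ axis. Thus $\Lambda$ is a number $\kappa\in[0,1]$.

The terms $\langle V^xA\Omega_L,\chi B\Omega_L\rangle$ are bounded in modulus by $\langle V^x|A|\Omega_L,|B|\Omega_L\rangle$. This decays exponentially in the distance, since charged operators have zero mean. We may therefore sum over $x$:

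$$\operatorname{Lim}\langle\hat A,\chi\hat B\rangle=\kappa\langle A,B\rangle_\pi. \tag{A6}$$

Take $B=A_n$, let $n\to\infty$ and use (A3). This gives

$$\operatorname{Lim}\langle\hat A,p\rangle=\kappa\langle A,\Psi\rangle_\pi,\qquad\operatorname{Lim}\langle\hat A,p-u\rangle=(\kappa-1)\langle A,\Psi\rangle_\pi. \tag{A7}$$

Both left sides are nonnegative for nonnegative $A$. So $\langle A,\Psi\rangle_\pi$ has the same weak sign for all such $A$, and it is not always zero. Starting from $-\Psi$ if necessary, we may assume that this sign is positive. Then (A7) forces $\kappa=1$.

Now take $A=B=S_0^+$. By (16), $\|A\|_\pi^2\ge\rho(S_0^-S_0^+)=4/3$. By (A6) there is $\delta>0$ with $\lim_L\|\chi_\delta\hat A\|^2>0$. Where $\chi_\delta=1$ we have $p>\delta\Phi\ge\delta\hat A/C_A$. Therefore

$$\langle S_0^+,\Psi\rangle_\pi=\lim_L\langle\hat A,p\rangle\ge\frac{\delta}{C_A}\lim_L\|\chi_\delta\hat A\|^2>0.\qquad∎$$
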